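\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{teo}[lm]{Theorem}
\newtheorem{prop}[lm]{Proposition}
\newtheorem{coro}[lm]{Corollary}
\numberwithin{equation}{section}

\title[The Szeg\H{o}--Weinberger inequality for the $p-$Laplacian]{The Szeg\H{o}--Weinberger inequality for the $p-$Laplacian in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $1<p<\infty$, we prove that balls are the only maximizers of the first nontrivial Neumann eigenvalue of the $p-$Laplacian among bounded open sets of given measure, provided the dimension is large enough. No convexity or symmetry is assumed. The same is true in every dimension if $p$ is close to $2$, and for every $p$ among centrally symmetric planar sets.
\end{abstract}

\maketitle
\tableofcontents

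\section{Introduction}

\subsection{Overview}
Let $N\ge2$ and $1<p<\infty$. The first nontrivial Neumann eigenvalue of the $p-$Laplacian on a bounded open set $\Omega\subset\mathbb R^N$ is
\begin{equation}\label{mu}
\mu_p(\Omega)=\inf\left\{\frac{\int_\Omega|\nabla v|^p\,dx}{\min_{t\in\mathbb R}\int_\Omega|v-t|^p\,dx}\ :\ v\in W^{1,p}(\Omega)\mbox{ not constant}\right\}.
\end{equation}
The minimum in the denominator is attained at $t=0$ exactly when $\int_\Omega|v|^{p-2}v\,dx=0$. We write $\lambda_p(\Omega)$ for the first Dirichlet eigenvalue and $B$ for the unit ball.

By the Faber--Krahn inequality, balls minimize $\lambda_p$ under a measure constraint, for every $p$. The expected Neumann counterpart is
\begin{equation}\label{SW}
\mu_p(\Omega)\le\mu_p(B)\left(\frac{|B|}{|\Omega|}\right)^{\frac pN}.
\end{equation}
For $p=2$ this is the theorem of Szeg\H{o} \cite{Sz} and Weinberger \cite{We}. Its limit versions are known for $p=\infty$ (see \cite{EKNT,RS}) and, for convex planar sets, for $p=1$ (see \cite{EFKNT}). To our knowledge, \eqref{SW} has not been established for any other exponent, in any dimension; see \cite{BNT} and the survey \cite{KH}. Its analogue for the fractional Laplacian has recently been disproved \cite{BoPa}.

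The closest result is due to Brasco, Nitsch and Trombetti \cite{BNT}. From a sharp bound in terms of the diameter, they deduced that for {\it convex} sets \eqref{SW} holds with $\mu_p(B)$ replaced by the strictly larger constant $\lambda_p(B)$. They regarded this as evidence for \eqref{SW}, which is the subject of the present paper.

\subsection{The sharp inequality}
Our main result is Theorem \ref{teo:main}. It asserts that
\begin{center}
{\it for every $1<p<\infty$ there is $N_0$ such that \eqref{SW} holds\\ for all bounded open sets $\Omega\subset\mathbb R^N$ with $N\ge N_0$.}
\end{center}
The threshold $N_0$ is locally uniform in $p$. Equality holds only if $\Omega$ is a ball up to a null set. In fact we obtain a remainder term which is quadratic in the Fraenkel asymmetry
\[
\mathcal A(\Omega)=\inf\left\{\frac{|\Omega\triangle B'|}{|\Omega|}\ :\ B'\mbox{ ball with }|B'|=|\Omega|\right\},
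\]
as Brasco and Pratelli \cite{BrPr} did for $p=2$.

As in \cite{We}, we extend an eigenfunction of $B$ constantly along rays and use its rotations as test functions on $\Omega$. For $p\ne2$ there are three obstacles.
\begin{itemize}
\item Variables do not separate, so Weinberger's monotonicity of the averaged energy cannot be read from an ODE. We get a substitute from minimality alone, for the lowest {\it odd} eigenfunction of the ball (Lemma \ref{lm:gain}).
\item It is not evident that $\mu_p(B)$ is attained by an odd function. We prove this in high dimension and in the plane. For the quotient $\|\nabla u\|_2/\|u\|_q$ on functions with zero mean, both oddness and its failure occur, as shown by Gir\~ao and Weth \cite{GW}.
\item Each rotation of the test function has its own constraint $\int_\Omega|v|^{p-2}v\,dx=0$. These are infinitely many conditions, and a translation of $\Omega$ provides only $N$ parameters.
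\end{itemize}
The last obstacle is the main one. We regard the error in the constraint as a function of the axis of the test function, and use the translation to cancel its spherical harmonics of degree one. We then show that the cost of all the higher harmonics is a small fraction of the gain in Weinberger's comparison, however near to or far from the ball $\Omega$ is.

Two ideas from high-dimensional probability enter here. That removing the linear harmonics improves concentration is the principle of Bobkov, Chistyakov and G\"otze \cite{BCG}. The use of hypercontractivity to bound the low harmonics of a small set goes back to Kahn, Kalai and Linial \cite{KKL}, and on the sphere to Klartag and Regev \cite{KR}.

\subsection{Low dimensions}
We also prove \eqref{SW}, with its equality cases, in two situations where $N$ need not be large:
\begin{itemize}
\item for all bounded open sets and {\it all $N\ge2$}, if $|p-2|\le\varepsilon_0$, where $\varepsilon_0>0$ is an absolute constant (Theorem \ref{teo:near});
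\item for {\it all $1<p<\infty$}, if $\Omega\subset\mathbb R^2$ is centrally symmetric (Theorem \ref{teo:sym}).
\end{itemize}
We do not prove \eqref{SW} for all pairs $(p,N)$. Moreover, $N_0$ and $\varepsilon_0$ rely on compactness arguments and are not explicit.

\subsection{Plan of the paper}
Section \ref{sec:2} contains the tools which are valid for all $p$ and $N$. The main theorem is proved in Section \ref{sec:3}. Section \ref{sec:4} treats low dimensions and a consequence for nodal domains. Appendix \ref{sec:A} concerns the ball only: there we show that $\mu_p(B)$ is attained by an odd function in the cases we need.

\section{Preliminaries}\label{sec:2}

We set $B^+=B\cap\{x_1>0\}$ and $S=\partial B$. We denote by $\sigma$ the uniform probability measure on $S$ and put $dm=dx/|B|$. In polar coordinates $x=r\theta$ we have $dm=d(r^N)\,d\sigma$. We write
\[
\langle v\rangle_r=\int_Sv(r\theta)\,d\sigma,\qquad f(t)=|t|^{p-2}t.
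\]
Unless otherwise stated, $c,C$ and the constants implied by $\simeq$ are positive and depend only on a compact interval $I\subset(1,\infty)$ containing $p$. In particular, {\it they do not depend on $N$}. We recall that for vectors $a,b$
\begin{equation}\label{breg}
\mathcal R(a,b):=|b|^p-|a|^p-p\,|a|^{p-2}a\cdot(b-a)\simeq(|a|+|b-a|)^{p-2}\,|b-a|^2.
\end{equation}

The lowest odd eigenvalue of the ball is
\[
\tau=\min\left\{\frac{\int_B|\nabla v|^p\,dx}{\int_B|v|^p\,dx}\ :\ v\in W^{1,p}(B)\setminus\{0\}\mbox{ odd in }x_1\right\}\ge\mu_p(B).
\]
We call a function {\it axial} if it depends only on $r$ and on the latitude $\vartheta=\arcsin(x_1/r)$, and is nondecreasing in $\vartheta$. Cap symmetrization preserves the distribution function on each sphere and does not increase $\int_B|\nabla v|^p$ (see \cite{Ba}). Hence $\mu_p(B)$ has an axial minimizer $u$ with $\int_Bf(u)=0$. By symmetrizing $|v|\,1_{B^+}$ and reflecting, we see that $\tau$ has an odd axial minimizer $w$. The letters $u,w$ will keep this meaning. Both functions solve
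\begin{equation}\label{eq}
-\Delta_pv=\Lambda f(v)\ \mbox{ in }B,\qquad\partial_rv=0\ \mbox{ on }S,
\end{equation}
with $\Lambda=\mu_p(B)$ and $\Lambda=\tau$, respectively. They are bounded and belong to $C^{1,\alpha}(\overline B)$ by \cite{Li}, and $w>0$ in $B^+$ by Harnack's inequality \cite{Tr}. In a fixed dimension, the estimates of \cite{Li,Tr} are uniform for $p\in I$.

By composing $u$ with the flow of a field $\xi$ tangent to $S$ and differentiating the quotient \eqref{mu}, we get
\begin{equation}\label{stress}
\int_BT_u:D\xi\,dx=0,\qquad T_u=\big(|\nabla u|^p-\mu_p(B)|u|^p\big)\,\mathrm{Id}-p\,|\nabla u|^{p-2}\,\nabla u\otimes\nabla u.
\end{equation}
The optimal $t$ tends to $0$ with the perturbation and does not contribute at first order. By approximation, $\xi$ may be Lipschitz.

We first estimate the price of violating the constraint.

\begin{lm}\label{lm:loss}
Let $m(\Omega)=1$ and let $v$ be bounded. Set
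\[
b=\int_\Omega f(v)\,dm,\qquad\mathcal E(v)=\int_\Omega|v|^p\,dm-\min_t\int_\Omega|v-t|^p\,dm.
\]
Then, with norms taken in $L^p(\Omega,m)$, we have $\mathcal E(v)\le2p\,|b|\,\|v\|_p$ and
\[
\mathcal E(v)\le C\,b^2\,\|v\|_p^{2-p}\ \mbox{ if }p\le2,\qquad
\mathcal E(v)\le C\min\left\{\frac{b^2}{\int_\Omega|v|^{p-2}\,dm},\,1+b^2\right\}\ \mbox{ if }p>2.
\]
\end{lm}
\begin{proof}
The optimal $t$ satisfies $|t|\le2\|v\|_p$, and convexity gives $\mathcal E(v)\le p\,|b|\,|t|$. Since $\int_\Omega f(v-t)\,dm=0$ and $f$ is increasing,
\[
|b|=\int_\Omega|f(v)-f(v-t)|\,dm\ge c\,|t|\int_\Omega(|v|+|t|)^{p-2}\,dm.
\]
For $p\le2$ the last integral is at least $(3\|v\|_p)^{p-2}$, by Jensen's inequality. For $p>2$ it dominates both $\int_\Omega|v|^{p-2}\,dm$ and $|t|^{p-2}$.
\end{proof}

Let $v\in C^1(\overline B)$ solve \eqref{eq}, and let $\mathcal O=\{x\in B:\nabla v\ne0\}$. In $\mathcal O$ the function $v$ is $C^2$ and $V=\Lambda(p-1)|v|^{p-2}$ is locally integrable. Let $A$ be the differential of $a\mapsto|a|^{p-2}a$ at $\nabla v$, and set $L\eta=-\mathrm{div}(A\nabla\eta)-V\eta$. By the invariances of the equation, we have weakly in $\mathcal O$
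\begin{equation}\label{jacobi}
Lv=0,\qquad L(\xi\cdot\nabla v)=0,\qquad L(x\cdot\nabla v)=p\,\Lambda f(v),
\end{equation}
where $\xi$ is any infinitesimal rigid motion. The following maximum principle needs no information on the critical set.

\begin{lm}\label{lm:max}
Let $U\subset B$ be open. Let $\eta\in C(\overline U)$ be such that $\eta\le0$ on $\partial U$ and $|\eta|\le2|\nabla v|$. Suppose that in $U\cap\mathcal O$ the functions $\eta,\psi$ are $C^1$, with $\psi>0$ and $L\eta\le0=L\psi$. Then each component of $\{\eta>0\}$ is a component of $U\cap\mathcal O$, on which $\eta$ is a constant multiple of $\psi$.
\end{lm}
\begin{proof}
We have $V|\nabla v|^2\in L^1(\mathcal O)$. This is clear for $p\ge2$. For $p<2$, testing \eqref{eq} with $(v^2+\delta)^{(p-2)/2}v$ and letting $\delta\to0$ gives $V|\nabla v|^p\in L^1(\mathcal O)$, which is stronger.

For $\delta>0$, the function $\zeta=(\eta-\delta)_+$ has compact support in $U\cap\mathcal O$. We test $L\eta\le0$ with $\zeta$ and $L\psi=0$ with $\zeta^2/\psi$, and subtract:
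\[
\int\psi^2\,A\nabla(\zeta/\psi)\cdot\nabla(\zeta/\psi)\,dx\le\int V\,\delta\,\zeta\,dx.
\]
Since $\delta\zeta\le4|\nabla v|^2$, the right-hand side tends to $0$ with $\delta$. By Fatou's lemma, $\eta/\psi$ is constant on each component of $\{\eta>0\}$. Such a component is therefore relatively closed in $U\cap\mathcal O$.
\end{proof}

\begin{lm}\label{lm:mono}
For $0<\vartheta<\pi/2$ we have $0\le r\,w_r\le\tan\vartheta\ w_\vartheta$.
\end{lm}
\begin{proof}
We use Lemma \ref{lm:max} with $\psi=w$. The function $\eta=-x\cdot\nabla w$ vanishes on $\partial B^+$. By \eqref{jacobi} it satisfies $L\eta<0$, so it cannot be a multiple of $w$ on an open subset of $B^+\cap\mathcal O$. Thus $\eta\le0$.

Next take $\eta=\partial_2w$ and $U=B^+\cap\{x_2>0\}$. Then $\eta=0$ on the flat parts of $\partial U$. On the spherical part $\eta\le0$, because $w_r=0$ and $w_\vartheta\ge0$ there. If $\eta$ were a positive multiple of $w$ on a component of $\{\eta>0\}$, this component would be closed in $U$, hence equal to $U$. This is impossible, since $\eta=0<w$ on $B^+\cap\{x_2=0\}$. Thus $\partial_2w\le0$ in $U$, which is the second inequality.
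\end{proof}

From now on, $u$ and $w$ are extended to $\mathbb R^N$ by $v(r\theta)=v(\theta)$ for $r>1$. For $v=u$ or $v=w$, we set
\[
D(r)=\langle|\nabla v|^p\rangle_r,\qquad M(r)=\langle|v|^p\rangle_r,\qquad h(r)=D(r)-\Lambda M(r).
\]
By \eqref{eq},
\begin{equation}\label{out}
\int_Bh\,dm=0,\qquad h(1)-h(r)=(1-r^{-p})\,D(1)\quad\mbox{for }r\ge1.
\end{equation}
The next lemma replaces Weinberger's computation with Bessel functions.

\begin{lm}\label{lm:gain}
For $v=w$ and $0\le r<1$, we have
\[
h(r)-h(1)\ge\frac12\int_r^1D(t)\,t^{N-1}\,dt.
\]
\end{lm}
\begin{proof}
Fix $0<r<1$. Let $\nu_r$ be the probability measure $Nt^{N-1}dt/(1-r^N)$ on $(r,1)$, and let $H(r)=\int h\,d\nu_r$. The function $\widetilde w(t\theta)=w(\min\{t,r\}\,\theta)$ is odd in $x_1$, so that
\[
\int_B\big(|\nabla\widetilde w|^p-\tau|\widetilde w|^p\big)\,dm\ge0=\int_Bh\,dm.
\]
The contributions of $\{|x|<r\}$ cancel. For $t>r$ we have $\langle|\nabla\widetilde w|^p\rangle_t\le(r/t)^pD(r)$. Hence
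\[
h(r)-H(r)\ge D(r)\int\Big(1-\frac{r^p}{t^p}\Big)\,d\nu_r\ge D(r)\int(t-r)\,d\nu_r\ge\frac{1-r}2\,D(r),
\]
where we used that $\nu_r$ has increasing density. It follows that
\[
-H'(r)=\frac{Nr^{N-1}}{1-r^N}\,\big(h(r)-H(r)\big)\ge\frac12\,r^{N-1}D(r).
\]
We conclude by integrating, since $h\ge H$ and $H(1^-)=h(1)$.
\end{proof}

We finish with the averaging argument. The symbol $\mathbb E$ denotes the mean over $Q\in O(N)$.

\begin{lm}\label{lm:average}
Let $m(\Omega)=1$ and $v\in\{u,w\}$. If $(1-r)(h(r)-h(1))\ge0$ for all $r$, then
\[
\big(\Lambda-\mu_p(\Omega)\big)\,\Theta\ge\int_{\Omega\triangle B}|h-h(1)|\,dm-\Lambda\,\mathbb E\,\mathcal E(v\circ Q)
\]
for some $0<\Theta\le\sup M$.
\end{lm}
\begin{proof}
Set $\Theta=\mathbb E\min_t\int_\Omega|v\circ Q-t|^p\,dm$. By \eqref{mu},
\[
\mu_p(\Omega)\,\Theta\le\int_\Omega D\,dm=\int_\Omega h\,dm+\Lambda\,\Theta+\Lambda\,\mathbb E\,\mathcal E(v\circ Q).
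\]
As $\int_Bh\,dm=0$ and $m(\Omega)=m(B)$, we have $\int_\Omega h\,dm=-\int_{\Omega\triangle B}|h-h(1)|\,dm$.
\end{proof}

We will also use Weinberger's centering. If $\beta\not\equiv0$ is continuous and nondecreasing on $[0,\infty)$ and $\beta(0)=0$, then after a translation of $\Omega$
\begin{equation}\label{center}
\int_\Omega\beta(r)\,\theta\,dm=0.
\end{equation}
It suffices to put the origin at a minimum point of the coercive $C^1$ function $z\mapsto\int_\Omega\int_0^{|x-z|}\beta(t)\,dt\,dx$.

\section{The Szeg\H{o}--Weinberger inequality in high dimension}\label{sec:3}

\begin{teo}\label{teo:main}
Let $I\subset(1,\infty)$ be a compact interval. There exist $N_0$ and $c>0$, depending only on $I$, such that for every $p\in I$, every $N\ge N_0$ and every bounded open set $\Omega\subset\mathbb R^N$
\begin{equation}\label{main}
\mu_p(\Omega)\le\mu_p(B)\left(\frac{|B|}{|\Omega|}\right)^{\frac pN}\left(1-\frac cN\,\mathcal A(\Omega)^2\right).
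\end{equation}
In particular \eqref{SW} holds, and it is strict unless $\Omega$ is a ball up to a null set.
\end{teo}

In this section $N$ is large, depending on $I$. We take $v=w$, normalized by $M(1)=1$. By Lemma \ref{lm:mono}, $|w|$ is nondecreasing along rays, so that $M\le1$. By scaling we assume $m(\Omega)=1$. Both the gain and the loss in Lemma \ref{lm:average} will be compared with
\[
G=\int_{\Omega\triangle B}\gamma(r)\,dm,\qquad\mbox{where}\quad\gamma(r)=\min\left\{1,\ \frac1N\log\big(1+|r^N-1|\big)\right\}.
\]
The proof requires two lemmas.

\begin{lm}\label{lm:free}
We have $\tau\simeq N^{p/2}$ and $m(B\cap\{|w|\ge c\})\ge c$. Moreover, for every $r>0$,
\[
\langle|w|^{2p}\rangle_r\le C\qquad\mbox{and}\qquad|h(r)-h(1)|\ge c\,\tau\,\gamma(r).
\]
\end{lm}
\begin{proof}
By the isoperimetric inequality on $(S,\sigma)$, a set of measure $\delta\le1/2$ has boundary measure at least $c\,\delta\sqrt{N\log(1/\delta)}$ (see \cite{BL}). By the coarea formula for $|\phi|^p$ and H\"older's inequality, we obtain
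\begin{equation}\label{FK}
\|\nabla\phi\|_p\ge c\,\sqrt{N\log(1/\delta)}\ \|\phi\|_p
\end{equation}
for every Lipschitz $\phi$ which vanishes outside a set of measure $\delta$. The same holds on $(B,m)$, because $m$ is the image of the uniform measure on the unit sphere of $\mathbb R^{N+2}$ under orthogonal projection.

We apply \eqref{FK} to $w_+$, with $\delta=1/2$. This gives $\tau\ge cN^{p/2}$ and $D(r)\ge cN^{p/2}M(r)$ for $r\le1$. The test function $x_1$ gives $\tau\le CN^{p/2}$.

In the rest of the proof, norms are taken in $L^p(B,m)$. Testing \eqref{eq} with $|w|^pw$ yields $\|\nabla(w^2)\|_p\le C\sqrt N\,\|w^2\|_p$. The set $B\cap\{w^2>\delta^{-2/p}\}$ has measure at most $\delta$. Thus for $\delta$ small, depending only on $I$, \eqref{FK} gives
\[
\|(w^2-\delta^{-2/p})_+\|_p\le\tfrac12\,\|w^2\|_p,\qquad\mbox{whence}\qquad\|w^2\|_p\le C.
\]
For $\phi=w$ and $\phi=w^2$, the divergence theorem gives
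\[
\langle|\phi|^p\rangle_1=\int_B\Big(|\phi|^p+\frac pN\,f(\phi)\,x\cdot\nabla\phi\Big)\,dm\le\big(1+CN^{-1/2}\big)\,\|\phi\|_p^p.
\]
Therefore $\langle|w|^{2p}\rangle_r\le\langle|w|^{2p}\rangle_1\le C$ and $\|w\|_p^p\ge3/4$. The bound on $m(B\cap\{|w|\ge c\})$ follows from the Paley--Zygmund inequality.

Since $M\le1$ is nondecreasing and $\int_BM\,dm\ge3/4$, we have $M\ge1/2$, and thus $D\ge c\,\tau$, for $1/2\le r^N\le1$. Lemma \ref{lm:gain} then gives $h(r)-h(1)\ge c\,\tau(1-r^N)/N\ge c\,\tau\gamma(r)$ for $r<1$. For $r>1$ we have $\gamma(r)=\min\{1,\log r\}$ and we use \eqref{out}.
\end{proof}

Let $\Pi$ be the orthogonal projection of $L^2(S,\sigma)$ on the spherical harmonics of degree at least $2$.

\begin{lm}\label{lm:harm}
Let $k(r,t)$ be a bounded Borel function with $\int_Sk(r,\theta_1)^2\,d\sigma\le1$ for every $r$. For $e\in S$, set $Z(e)=\int_\Omega k(r,\theta\cdot e)\,dm$. Then
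\begin{align}
\|\Pi Z\|_2^2&\le\iint_{\Omega\times\Omega}(\theta\cdot\theta')^2\,dm\,dm'+\frac1{N-1},\label{rough}\\
\|\Pi Z\|_2^2&\le C\left(\frac GN+G^2\right).\label{fine}
\end{align}
\end{lm}
\begin{proof}
Let $d_\ell$ be the dimension of the space of spherical harmonics of degree $\ell$, and let $P_\ell$ be the corresponding Gegenbauer polynomial, with $P_\ell(1)=1$. We write $k(r,t)=\sum_\ell a_\ell(r)\sqrt{d_\ell}\,P_\ell(t)$, so that $\sum_\ell a_\ell(r)^2\le1$. The Funk--Hecke formula gives
\begin{equation}\label{FH}
\|\Pi Z\|_2^2=\iint_{\Omega\times\Omega}\ \sum_{\ell\ge2}a_\ell(r)\,a_\ell(r')\,P_\ell(\theta\cdot\theta')\,dm\,dm'.
\end{equation}
By Laplace's formula, $P_\ell(t)$ is the mean of $(t+i\sqrt{1-t^2}\,\omega_1)^\ell$ as $\omega$ ranges over the unit sphere of $\mathbb R^{N-1}$. Hence $|P_\ell|\le1$ and
\begin{equation}\label{laplace}
|P_\ell(t)|\le t^2+\frac1{N-1}\quad(\ell\ge2),\qquad|P_\ell(t)|\le2\,t^4+\frac C{N^2}\quad(\ell\ge4).
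\end{equation}
The first bound proves \eqref{rough}.

Now let $E\subset S$ have measure $\delta>0$, and put $q=2+2\log(1/\delta)$. We claim that
\begin{equation}\label{level}
\iint_{E\times E}P_\ell(\theta\cdot\theta')\,d\sigma\,d\sigma'\le C\,\delta^2\min\{1,q/N\}^2\qquad\mbox{for every }\ell\ge2.
\end{equation}
We can assume $q\le N$. A spherical harmonic $\phi$ of degree $\ell$ satisfies the hypercontractive inequality $\|\phi\|_q\le(q-1)^{\ell/2}\|\phi\|_2$ (see \cite{Be}). Since $\delta^{-1/q}\le2$, H\"older's inequality gives $\int_E\phi\,d\sigma\le2\,\delta\,q^{\ell/2}\|\phi\|_2$. Thus the component of degree $\ell$ of $1_E$ has squared norm at most $4\delta^2q^\ell$. The left-hand side of \eqref{level} is this squared norm divided by $d_\ell$. For $\ell=2,3$ we have $d_\ell\ge cN^\ell$, and \eqref{level} follows. For $\ell\ge4$ we use \eqref{laplace} and
\[
\int_E(\theta\cdot\theta')^4\,d\sigma(\theta)\le2\,\delta\,\|\theta_1\|_{4q}^4\le C\,\delta\,(q/N)^2.
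\]
This proves the claim.

Set $s=r^N$, $E_s=\{\theta:r\theta\in\Omega\triangle B\}$ and $\delta(s)=\sigma(E_s)$. Up to an additive constant,
\[
Z(e)=\int_0^\infty\mathrm{sign}(s-1)\int_{E_s}k(r,\theta\cdot e)\,d\sigma\,ds.
\]
We apply Minkowski's inequality in $s$, and then the analogue of \eqref{FH} on each sphere. By \eqref{level},
\[
\|\Pi Z\|_2\le\frac CN\int_0^\infty\delta(s)\,\min\Big\{N,\,1+\log\frac1{\delta(s)}\Big\}\,ds.
\]
By concavity, $\delta\,(1+\log(1/\delta))\le a+\delta\log(1/a)$ for every $0<a\le1$. We choose $a=(1+|s-1|/\eta)^{-2}$ with $0<\eta\le1$. Then $\int_0^\infty a\,ds\le2\eta$ and $\log(1/a)\le(2/\eta)\log(1+|s-1|)$. Therefore
\[
\|\Pi Z\|_2\le C\left(\frac\eta N+\frac G\eta\right).
\]
Minimizing over $\eta\in(0,1]$ gives \eqref{fine}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
By Proposition \ref{prop:high}, we have $\tau=\mu_p(B)$. Since $\mathcal A(\Omega)\le2$, we can assume $\mu_p(\Omega)\ge\tau/2$. For $e\in S$, let $w_e$ be the rotated copy of $w$ whose axis points in the direction $e$. We set
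\[
b(e)=\int_\Omega f(w_e)\,dm,\qquad\overline{\mathcal E}=\int_S\mathcal E(w_e)\,d\sigma(e)=\mathbb E\,\mathcal E(w\circ Q).
\]

\noindent\emph{Choice of the origin.}
The function $\beta(r)=\sqrt N\,\langle f(w)\,\theta_1\rangle_r$ vanishes at $0$ and is nondecreasing, by Lemma \ref{lm:mono}. We translate $\Omega$ so that \eqref{center} holds. The function $b$ is odd and
\[
\int_Sb(e)\,e\,d\sigma=N^{-1/2}\int_\Omega\beta(r)\,\theta\,dm=0.
\]
Thus $b=\Pi b$. Since $\sigma(\{\sqrt N|\theta_1|\le t\})\le Ct$, Lemma \ref{lm:free} also gives
\begin{equation}\label{beta}
0\le\beta\le C,\qquad\int_\Omega\beta\,dm\ge\int_B\beta\,dm=\int_B|w|^{p-1}\sqrt N\,|\theta_1|\,dm\ge c.
\end{equation}

\noindent\emph{The loss is small.}
Fix $e\in S$. We test \eqref{mu} with the $1-$Lipschitz function $\min\{r,1\}\,\theta\cdot e$. As $\mu_p(\Omega)\ge cN^{p/2}$ and $\int_B(1-r)\,dm\le1/N$, there is $t\in\mathbb R$ such that
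\[
\int_\Omega|\theta\cdot e-t|\,dm\le CN^{-1/2}.
\]
By \eqref{center} we have $t\int_\Omega\beta\,dm=\int_\Omega\beta\,(t-\theta\cdot e)\,dm$, so \eqref{beta} gives $|t|\le CN^{-1/2}$. Hence $\int_\Omega(\theta\cdot e)^2\,dm\le CN^{-1/2}$ for every $e\in S$.

By Lemma \ref{lm:free}, we can apply Lemma \ref{lm:harm} to the kernel $f(w)/C$. From \eqref{rough} we get $\|b\|_2\le CN^{-1/4}$. The first bound of Lemma \ref{lm:loss} then yields
\begin{equation}\label{small}
\overline{\mathcal E}\le C\,\|b\|_2\left(1+\int_\Omega\langle|w|^{2p}\rangle_r\,dm\right)^{\frac12}\le CN^{-1/4}.
\end{equation}

\noindent\emph{The loss is small compared with $G$.}
Set $j=p$ if $p\le2$, and $j=p-2$ if $p>2$. Let
\[
Y(e)=\int_\Omega|w_e|^j\,dm,\qquad\overline Y=\int_SY\,d\sigma=\int_\Omega\langle|w|^j\rangle_r\,dm.
\]
By monotonicity along rays and Lemma \ref{lm:free}, we have $c\le\int_B|w|^j\,dm\le\overline Y\le1$. We claim that for every $e\in S$
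\[
\mathcal E(w_e)\le C\,b(e)^2+C\,\big(Y(e)-\overline Y\big)^2.
\]
If $|Y(e)-\overline Y|\le\overline Y/2$, Lemma \ref{lm:loss} gives $\mathcal E(w_e)\le C\,b(e)^2$. Otherwise $1+Y(e)\le C\,(Y(e)-\overline Y)^2$. In this case we use $\mathcal E(w_e)\le Y(e)$ for $p\le2$, and $\mathcal E(w_e)\le C(1+b(e)^2)$ for $p>2$. This proves the claim.

Since $Y$ is even, $Y-\overline Y=\Pi Y$. We integrate the claim and apply \eqref{fine} to $b$ and $Y$. This gives $\overline{\mathcal E}\le C\,(G/N+G^2)$. Together with \eqref{small} and $\min\{G^2,N^{-1/4}\}\le N^{-1/8}G$, it implies
\[
\overline{\mathcal E}\le C\,N^{-1/8}\,G.
\]

\noindent\emph{Conclusion.}
By Lemmas \ref{lm:gain}, \ref{lm:average} and \ref{lm:free}, for some $0<\Theta\le1$ we have
\[
\big(\tau-\mu_p(\Omega)\big)\,\Theta\ge\big(c-CN^{-1/8}\big)\,\tau\,G.
\]
Thus $\mu_p(\Omega)\le\tau\,(1-cG/2)$ for large $N$. Finally, let $a=m(B\setminus\Omega)\ge\mathcal A(\Omega)/2$. Then
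\[
G\ge\frac1N\int_0^a\log(1+t)\,dt\ge\frac{a^2}{4N},
\]
and \eqref{main} follows.
\end{proof}

\section{The case of low dimensions}\label{sec:4}

\subsection{The case of $p$ close to $2$}
Here the constraint is almost linear, and we do not need to know that $u$ is odd.

\begin{teo}\label{teo:near}
There is an absolute constant $\varepsilon_0>0$ such that \eqref{SW} holds for $|p-2|\le\varepsilon_0$, every $N\ge2$ and every bounded open set $\Omega\subset\mathbb R^N$. The inequality is strict unless $\Omega$ is a ball up to a null set.
\end{teo}
\begin{proof}
Theorem \ref{teo:main} with $I=[3/2,3]$ leaves finitely many dimensions. We can therefore fix $N$ and let constants depend on it. We take $v=u$, normalized by $\|u\|_\infty=1$.

A fixed test function shows that $\limsup_{p\to2}\mu_p(B)\le\mu_2(B)$. By the $C^{1,\alpha}$ estimates, the functions $u$ are precompact in $C^1(\overline B)$ as $p\to2$, and every limit is a normalized axial minimizer for $p=2$. There is only one such minimizer, namely $u_2=g(r)\,\theta_1$, where $g$ is Weinberger's increasing profile. Hence $u\to u_2$ in $C^1(\overline B)$ and $\mu_p(B)\to\mu_2(B)$.

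Set $R(r)=\langle|\nabla u|^{p-2}u_r^2\rangle_r$. In \eqref{stress} we take $\xi=r^{1-N}\varphi(r)\,\theta$ with $\varphi\in C_0^\infty(0,1)$. This gives $(h-pR)'=-p\,(D-NR)/r$. As $R(1)=0$,
\[
h(r)-h(1)=p\,R(r)+p\int_r^1\big(D(t)-NR(t)\big)\,\frac{dt}t.
\]
For $p=2$ we have $D(1)-NR(1)>0$. By the $C^1$ convergence, there is $r_0<1$ such that $h(r)-h(1)\ge c\,(1-r)$ on $[r_0,1]$ for all $p$ close to $2$. The same bound holds on $[0,r_0]$, by uniform convergence and Lemma \ref{lm:gain} for $p=2$, where $u_2$ is a multiple of $w$.

Let $m(\Omega)=1$. We impose \eqref{center} with $\beta(r)=g(\min\{r,1\})$, and put $a=m(B\setminus\Omega)$. By the above and \eqref{out}, Lemma \ref{lm:average} applies, and
\[
\int_{\Omega\triangle B}|h-h(1)|\,dm\ge c\,a^2.
\]
For $Q\in O(N)$, the function $u_2\circ Q$ has zero integral on both $\Omega$ and $B$, and $f(u\circ Q)$ has zero integral on $B$. Thus
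\[
\left|\int_\Omega f(u\circ Q)\,dm\right|=\left|\int(1_\Omega-1_B)\,\big(f(u)-u_2\big)\circ Q\,dm\right|\le2\,a\,\delta_p,
\]
where $\delta_p=\|f(u)-u_2\|_\infty\to0$ as $p\to2$.

For $p$ close to $2$, we have $|u|\ge c$ on a subset of $B$ of measure $3/4$. If $a\le1/2$, then $|u\circ Q|\ge c$ on a subset of $\Omega$ of measure $1/4$, and Lemma \ref{lm:loss} gives $\mathcal E(u\circ Q)\le C\delta_p^2a^2$. If $a>1/2$, its first bound gives $\mathcal E(u\circ Q)\le C\delta_pa^2$. In both cases Lemma \ref{lm:average} yields $\mu_p(B)-\mu_p(\Omega)\ge c\,a^2/2$ for $p$ close to $2$, uniformly in $\Omega$.
\end{proof}

\subsection{The case of symmetric planar sets}

\begin{teo}\label{teo:sym}
Let $1<p<\infty$ and let $\Omega\subset\mathbb R^2$ be a bounded open set with $\Omega=-\Omega$. Then \eqref{SW} holds, and it is strict unless $\Omega$ is a disc up to a null set.
\end{teo}
\begin{proof}
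Let $m(\Omega)=1$. Since $w(-x)=-w(x)$, we have $\mathcal E(w\circ Q)=0$ for every $Q$. Moreover $D(1)>0$, because $w\not\equiv0$ on $S$ by Lemma \ref{lm:mono}. Lemmas \ref{lm:gain} and \ref{lm:average} give $\mu_p(\Omega)\le\tau$, with strict inequality if $|\Omega\triangle B|>0$. By Proposition \ref{prop:plane}, $\tau=\mu_p(B)$.
\end{proof}

The bound by $\tau$ in this proof holds in every dimension. Thus for centrally symmetric sets \eqref{SW} is reduced, for all $p$ and $N$, to the identity $\mu_p(B)=\tau$.

\subsection{A consequence for nodal domains}
For convex sets, the following is proved in \cite[Proposition 5.1]{BNT} by an argument which goes back to Pleijel.

\begin{coro}
Let $\Omega$ be a bounded Lipschitz domain covered by Theorem \ref{teo:main}, \ref{teo:near} or \ref{teo:sym}. Then $\mu_p(\Omega)<\lambda_p(\Omega)$, and no nodal domain of an eigenfunction for $\mu_p(\Omega)$ is compactly contained in $\Omega$.
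\end{coro}
\begin{proof}
Let $|\Omega|=|B|$. By \eqref{SW}, the convex case and the Faber--Krahn inequality, $\mu_p(\Omega)\le\mu_p(B)<\lambda_p(B)\le\lambda_p(\Omega)$. The restriction of an eigenfunction to a nodal domain compactly contained in $\Omega$ would belong to $W^{1,p}_0(\Omega)$ and have Rayleigh quotient $\mu_p(\Omega)$, which is impossible.
\end{proof}

\appendix

\section{The eigenvalue of the ball}\label{sec:A}

\subsection{High dimension}

\begin{prop}\label{prop:high}
For $p\in I$ and $N$ large enough, depending only on $I$, we have $\mu_p(B)=\tau$.
\end{prop}
\begin{proof}
We reduce the problem to a thin wedge around the equator, where $w$ is almost linear. We use the variables $s=N\vartheta$ and $y=N\log r$, and write $\partial v=(v_s,v_y)$. For $v=v(s,y)$, the integral $\int_B(|\nabla v|^p-\tau|v|^p)\,dx$ is a fixed positive multiple of
\[
F(v)=\iint_{\{|s|<N\pi/2,\ y<0\}}\big(|\partial v|^p-\varepsilon\,|v|^p\big)\,\omega\,ds\,dy,
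\]
where
\[
\omega=e^{\kappa y}\cos^{N-2}(s/N),\qquad\kappa=1-\frac pN,\qquad\varepsilon=\tau\,N^{-p}\,e^{py/N}\le CN^{-1/2}.
\]
Here we used $\tau\le CN^{p/2}$. It is enough to find $t\in\mathbb R$ with $F(u-t)\ge0$. We fix $K\ge2$, to be chosen depending only on $I$, and take $N$ large depending on $K$ and $I$. The constants $c,C$ do not depend on $K$. In particular, $\omega\simeq e^{\kappa y}$ in the half-strip $\Sigma=\{|s|<K,\ y<0\}$.

\vskip.2cm\noindent\emph{Step 1: the shape of $w$ in $\Sigma$.}
By the Neumann condition, after even reflection of $w,\omega,\varepsilon$ across $y=0$, the function $w$ solves the planar equation
\[
-\mathrm{div}\big(\omega\,|\partial w|^{p-2}\partial w\big)=\varepsilon\,\omega f(w)\qquad\mbox{for }|s|<N\pi/2,\ y\in\mathbb R.
\]
By Harnack's inequality, $g(y):=w(1,y)>0$. We claim that for large $N$
\begin{equation}\label{linear}
|\partial w(s,y)-(g(y),0)|\le\tfrac12\,g(y)\qquad\mbox{in }\overline\Sigma.
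\end{equation}
Take any sequences $N_j\to\infty$, $p_j\to p$ in $I$ and $y_j\le0$, and consider the corresponding functions $W_j(s,y)=w(s,y_j+y)/g(y_j)$. The weights $\omega(s,y_j+y)/\omega(0,y_j)$ have locally uniformly Lipschitz logarithms. Along a subsequence they converge to a positive function of $y$ alone.

Since $W_j(1,0)=1$, Harnack's inequality bounds $W_j$ locally uniformly in $\{s>0\}$. As $W_j$ is odd and nondecreasing in $s$, it is locally uniformly bounded in $\mathbb R^2$. By the planar $C^{1,\alpha}$ estimates, a subsequence converges in $C^1_{\rm loc}(\mathbb R^2)$ to some $W$.

Lemma \ref{lm:mono} reads $0\le w_y\le\tan(s/N)\,w_s$ for $s>0$, $y\le0$. Hence $W_y=0$, and the limit equation says that $|W_s|^{p-2}W_s$ is constant. Thus $W=s$, which proves \eqref{linear}. As consequences,
\begin{equation}\label{linear2}
|\partial w|\simeq w_s\simeq g,\qquad|w|\simeq g\,|s|\quad\mbox{in }\overline\Sigma,\qquad\qquad0\le g'\le2g/N.
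\end{equation}

\noindent\emph{Step 2: reduction to $\Sigma$.}
Let $v=v(s,y)$ be Lipschitz on $\overline B$. For $\delta>0$, Picone's inequality \cite{AH} states that in $B^+$
\[
|\nabla v|^p\ge|\nabla w|^{p-2}\nabla w\cdot\nabla\left(\frac{|v|^p}{(w+\delta)^{p-1}}\right).
\]
We integrate it by parts on the cone $B\cap\{s>K\}$ and let $\delta\to0$. We do the same on the opposite cone. With $\Gamma=\{|s|=K,\ y<0\}$, we obtain
\[
F(v)\ge F_\Sigma(v):=\iint_\Sigma\big(|\partial v|^p-\varepsilon|v|^p\big)\,\omega\,ds\,dy-\int_\Gamma\rho\,|v|^p\,\omega\,dy,
\]
where $\rho=|\partial w|^{p-2}w_s/|w|^{p-1}\simeq K^{1-p}$ by \eqref{linear2}.

We choose $t,\alpha\in\mathbb R$ so that $z=u-t-\alpha w$ has zero mean on both squares $\{K-1<\pm s<K,\ -1<y<0\}$. This is possible because the means of $w$ on them are opposite and nonzero. By the equation and the definition of $\rho$, the function $\alpha w$ is a critical point of $F_\Sigma$, and $F_\Sigma(\alpha w)=0$. Hence
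\begin{equation}\label{expand}
\begin{split}
F_\Sigma(u-t)&=\iint_\Sigma\mathcal R(\alpha\partial w,\alpha\partial w+\partial z)\,\omega\\
&\quad-\iint_\Sigma\varepsilon\,\mathcal R(\alpha w,\alpha w+z)\,\omega-\int_\Gamma\rho\,\mathcal R(\alpha w,\alpha w+z)\,\omega.
\end{split}
\end{equation}

\noindent\emph{Step 3: a Poincar\'e inequality.}
We use the shifted power function (compare \cite{DE})
\[
\Phi(y,X)=\int_0^X\big(|\alpha|g(y)+\zeta\big)^{p-2}\zeta\,d\zeta\simeq\big(|\alpha|g(y)+X\big)^{p-2}X^2.
\]
It is convex in $X\ge0$ and satisfies $\Phi(y,2X)\le C\Phi(y,X)$. This implies $\Phi_X(y,X)X'\le\delta\,\Phi(y,X)+C_\delta\,\Phi(y,X')$ for every $\delta>0$. By \eqref{linear2}, we also have $|\Phi_y|\le C\Phi/N$. Set
\[
\mathcal D=\iint_\Sigma\Phi(y,|\partial z|)\,e^{\kappa y}\,ds\,dy,\qquad J(s)=\int_{-\infty}^0\Phi(y,|z(s,y)|)\,e^{\kappa y}\,dy.
\]
These are finite, since $z$ and $\partial z$ are bounded. We claim that
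\begin{equation}\label{poinc}
J(\pm K)\le C\,\mathcal D,\qquad J(s)\le C_K\,\mathcal D\quad\mbox{for }|s|\le K.
\end{equation}
On each of the two squares we have $\Phi(y,\cdot)\simeq\Phi(0,\cdot)$. The Poincar\'e inequality for this convex function, which follows from Jensen's inequality, bounds the integral of $\Phi(y,|z|)$ over the square by $C\mathcal D$.

Let $\chi(y)=\min\{1,-y\}$. The $y-$derivative of $\chi\,\Phi(y,|z|)\,e^{\kappa y}$ has zero integral over $\{K-1<s<K,\ y<0\}$. Therefore, with integrals over this set,
\[
\Big(\kappa-\frac CN\Big)\iint\chi\,\Phi(y,|z|)\,e^{\kappa y}\le C\mathcal D+\iint\chi\,\Phi_X(y,|z|)\,|z_y|\,e^{\kappa y}.
\]
Taking $\delta=1/4$ above and absorbing, we get $\int_{K-1}^KJ\,ds\le C\mathcal D$. The same holds on $(-K,-K+1)$. Integrating $z_s$ along horizontal segments and using Jensen's inequality, we obtain \eqref{poinc}. For $s=\pm K$ only segments of length at most $1$ are needed, so the constant does not depend on $K$.

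\vskip.2cm\noindent\emph{Step 4: conclusion.}
By \eqref{breg} and \eqref{linear2}, the first term of \eqref{expand} is at least $c\,\mathcal D$. Moreover, in $\overline\Sigma$
\[
\mathcal R(\alpha w,\alpha w+z)\le C\big(|\alpha|\,g\,|s|+|z|\big)^{p-2}z^2\le C\,\big(1+|s|^{p-2}\big)\,\Phi(y,|z|).
\]
Since $|s|^{p-2}$ is integrable near $0$, \eqref{poinc} yields
\[
F_\Sigma(u-t)\ge\Big(c-C_K\,N^{-1/2}-C\,\big(K^{1-p}+K^{-1}\big)\Big)\,\mathcal D.
\]
This is nonnegative if first $K$ and then $N$ are chosen large.
\end{proof}

\subsection{The plane}

\begin{prop}\label{prop:plane}
For $N=2$ and every $1<p<\infty$, we have $\mu_p(B)=\tau$.
\end{prop}
\begin{proof}
Set $\mu=\mu_p(B)$, $U=B\cap\{x_2>0\}$ and $\mathcal O=\{\nabla u\ne0\}$.

\vskip.2cm\noindent\emph{Step 1: strict monotonicity.}
For $|a|<1$, let $\psi_a=x_2\,\partial_1u-(x_1-a)\,\partial_2u$ be the derivative of $u$ along rotations about $(a,0)$. It vanishes for $x_2=0$. On $S\cap\overline U$ it equals $(1-ax_1)|\nabla u|$, since $u$ is axial and $u_r=0$ there.

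We first show that $\psi_a$ cannot vanish identically on a component of $U\cap\mathcal O$. If it did, $u$ and $|\nabla u|$ would be constant along the circular arcs centered at $(a,0)$ in that component. Such an arc stays in the component until it reaches $\partial U$. It cannot end on $S$, by the formula for $\psi_a$. Thus the component is a half-annulus, possibly with zero inner radius. On the full annulus $u$ is radial and strictly monotone, with zero radial derivative at both ends. Integrating \eqref{eq} there, we see that $u$ changes sign across a circle. Then $u$ is a Dirichlet eigenfunction of a disc contained in $B$, so that $\mu\ge\lambda_p(B)$. This contradicts \cite[Proposition 5.1]{BNT}.

Since $\psi_0\ge0$ in $U$, \eqref{jacobi} and the strong maximum principle now give $\psi_0>0$ in $U\cap\mathcal O$. We apply Lemma \ref{lm:max} with $\eta=-\psi_a$ and $\psi=\psi_0$. An identity $-\psi_a=k\psi_0$ with $k>0$ means $\psi_{a/(1+k)}=0$, which has been excluded. Hence $\psi_a\ge0$ in $U$, and again $\psi_a>0$ in $U\cap\mathcal O$. Taking $a=x_1$ at each point, we conclude that
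\begin{equation}\label{strict}
\partial_1u>0\quad\mbox{and}\quad x_2\,\psi_0>0\qquad\mbox{at all points of $B$ where }\nabla u\ne0\mbox{ and }x_2\ne0.
\end{equation}

\noindent\emph{Step 2: a topological reduction.}
Suppose that $\mu<\tau$. The function $v(x)=-u(-x_1,x_2)$ is another axial minimizer, so \eqref{stress} and \eqref{strict} hold for it too. The difference $z=u-v$ is even in both variables, and $z\not\equiv0$ because $u$ is not odd. Since $\int_B(f(u)-f(v))\,dx=0$, the function $z$ takes both signs in the quarter disc $\mathcal Q=\overline B\cap\{x_1\ge0,\ x_2\ge0\}$.

We will show that every component $\mathcal C$ of $\mathcal Q\cap\{z>0\}$ meets all three sides of $\mathcal Q$. Exchanging $u$ and $v$ gives the same for $\{z<0\}$. This is impossible: two disjoint, relatively open, connected sets meeting the three sides, together with the exterior of $\mathcal Q$, would give a planar embedding of the complete bipartite graph $K_{3,3}$.

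\vskip.2cm\noindent\emph{Step 3: $\mathcal C$ meets $S$ and $\{x_2=0\}$.}
If $\mathcal C$ misses $S$, let $E$ be the union of $\mathcal C$ and its three reflections, and let $\xi=(1,0)$. If instead $\mathcal C$ misses $\{x_2=0\}$, let $E$ be the union of $\mathcal C$ and its reflection across $\{x_1=0\}$, and let $\xi=(x_2,-x_1)$. In both cases $z=0$ on $\partial E\cap B$, and the field $1_E\min\{z/\delta,1\}\,\xi$ is admissible in \eqref{stress}. As $D\xi$ is skew-symmetric,
\[
\int_{E\cap\{z<\delta\}}(T_u-T_v)\,\xi\cdot\nabla z\,dx=0.
\]
A direct computation gives $(T_u-T_v)\,\xi\cdot\nabla z=-P-\mu\,(|u|^p-|v|^p)\,\xi\cdot\nabla z$, where
\[
P=(\xi\cdot\nabla u)\,\mathcal R(\nabla u,\nabla v)+(\xi\cdot\nabla v)\,\mathcal R(\nabla v,\nabla u).
\]
By \eqref{strict}, $P\ge0$ in $E$. On $E\cap\{z<\delta\}$ we have $|u|^p-|v|^p=O(\delta)$, and the measure of this set tends to $0$ with $\delta$. Thus
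\begin{equation}\label{flux}
\lim_{\delta\to0}\frac1\delta\int_{E\cap\{z<\delta\}}P\,dx=0.
\end{equation}
Suppose that $\nabla z\ne0$ at some point of $\partial E\cap B$. Near it, $E=\{z>0\}$ and $\partial E$ is a $C^1$ curve. Since $\partial_2z=0$ for $x_2=0$, we can move the point along this curve so that $x_2\ne0$. There $P>0$ by \eqref{strict}, which contradicts \eqref{flux}.

Hence the continuous field $X=|\nabla u|^{p-2}\nabla u-|\nabla v|^{p-2}\nabla v$ vanishes on $\partial E\cap B$. By \cite{CM}, if $\Delta_p\phi\in L^2_{\rm loc}$ then $|\nabla\phi|^{p-2}\nabla\phi\in W^{1,2}_{\rm loc}$. Therefore $1_EX\in W^{1,2}_{\rm loc}(B)$ and $-\mathrm{div}(1_EX)=\mu\,1_E\,(f(u)-f(v))$. We integrate over $\{|x|<r\}$ and let $r\to1$. The Neumann condition gives $\int_E(f(u)-f(v))\,dx=0$, which is absurd since $u>v$ in $E$.

\vskip.2cm\noindent\emph{Step 4: $\mathcal C$ meets $\{x_1=0\}$.}
Suppose not, and let $E\subset\{x_1>0\}$ be the union of $\mathcal C$ and its reflection across $\{x_2=0\}$. Since $u$ is axial, $u+v\ge0$ in $\mathcal Q$. If $v<0$ at a point of $\mathcal C$, then $v<0<u$ on the arc of $\{r=\mbox{const}\}$ joining it to $\{x_1=0\}$, and this arc would lie in $\mathcal C$. Thus $0\le v<u$ in $E$. By Harnack's inequality, either $v\equiv0$ or $v>0$ in the interior of $\mathcal C$.

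In the second case we argue as in \cite{DS}. Put $u_\delta=u+\delta$ and $v_\delta=v+\delta$. We test the equations of $u$ and $v$ with $1_E(u_\delta^p-v_\delta^p)/u_\delta^{p-1}$ and $1_E(v_\delta^p-u_\delta^p)/v_\delta^{p-1}$, respectively. After adding and dropping a nonnegative term, we get
\[
\int_Eu_\delta^p\,\mathcal R(\nabla\log v_\delta,\nabla\log u_\delta)\,dx\le\mu\int_E\left(\frac{u^{p-1}}{u_\delta^{p-1}}-\frac{v^{p-1}}{v_\delta^{p-1}}\right)(u_\delta^p-v_\delta^p)\,dx.
\]
The right-hand side tends to $0$ with $\delta$, so $v/u$ is constant in $E$.

In both cases $v=ku$ in $E$, with $0\le k<1$. Then $u\,1_E=z\,1_E/(1-k)$ is Lipschitz and vanishes for $x_1\le0$. Testing \eqref{eq} with it shows that its Rayleigh quotient is $\mu$. Its odd extension then gives $\tau\le\mu$, a contradiction.
\end{proof}

\end{document}
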